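\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}

\title[Euclid's algorithm in every genus]{Division and Euclid's algorithm for surface groups of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\geq 2$ and let $k$ be a field. We prove a division algorithm for $k\Gamma$ and a Euclidean algorithm for up to $2g-1$ elements. In particular, ideals with fewer than $2g$ generators are free, as conjectured by Avramidi. We also show that projective $k\Gamma$-modules of rank at most $4g-4$ are free, that this is sharp when $k\neq\mathbb F_2$, and that for every $g\geq2$ some finite $2$-complex with fundamental group $\Gamma$ is not standard.
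\end{abstract}
\maketitle

\section{Introduction}

This paper is about linear algebra over the group ring of a surface group, and about what it says on homotopy types of $2$-complexes. Throughout, $\Sigma$ is a closed orientable surface of genus $g\geq2$, $\Gamma$ is its fundamental group, $k$ is any field and $R=k\Gamma$. Modules and ideals are left modules and left ideals.

\subsection*{On division}
In the group algebra of a free group, two linearly dependent elements can be divided with remainder. This is due to Cohn \cite{cohn}, and Hog-Angeloni \cite{hog} found a geometric proof. Avramidi \cite{av} proved the same for surface groups of genus at least $e^{1000000}$, taking the size of an element to be its diameter in the hyperbolic plane. We remove the restriction on the genus by taking the size $|x|$ to be the diameter in an $\mathbb R$-tree $T$, described below, on which $\Gamma$ acts freely.

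\begin{theorem}[Division]\label{division}
If $x,y\in R$ satisfy a non-trivial relation $ax+by=0$ and $y\neq0$, then $x=qy+r$ for some $q,r\in R$ with $r=0$ or $|r|<|y|$.
\end{theorem}

For hyperbolic diameters the statement depends on the metric, and in each genus it fails for some metrics (see the end of Section \ref{sec:tree}).

\subsection*{Euclid's algorithm}
Diameters in $T$ do not form a discrete set, so Theorem \ref{division} does not show that repeated division stops. Our main theorem supplies a process that does stop, and not only for two elements. An \emph{elementary operation} on a tuple adds a left multiple of one entry to another.

\begin{theorem}[Euclid's algorithm]\label{euclid}
Let $n<2g$. Any $x_1,\dots,x_n\in R^N$ can be transformed by finitely many elementary operations into a tuple whose non-zero entries are linearly independent over $R$.
\end{theorem}

For a dependent pair, the entry that survives is a greatest common divisor.

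\subsection*{Algebraic applications}

\begin{corollary}\label{free}
Let $n<2g$.
\begin{enumerate}
\item Every submodule of $R^N$ with $n$ generators is free.
\item $\GL_n(R)$ is generated by elementary and diagonal matrices.
\item Every submodule of $\mathbb Z\Gamma^N$ with $n$ generators and $\mathbb Z$-torsion-free quotient is free.
\end{enumerate}
\end{corollary}

For ideals, part (1) was conjectured in \cite{av}. The bound in (1) and in Theorem \ref{euclid} is optimal, because the augmentation ideal has $2g$ generators and is not free. The best previous result is that of Avramidi and Delzant \cite{ad}, who prove (1) and (2) for groups acting on a $\delta$-hyperbolic space with displacement greater than $100\,\delta\log_2((n+1)!)$. Applied to hyperbolic surfaces, this needs $g$ to be large and reaches $n$ of order $\log g/\log\log g$.

For projective modules we can go about twice as far. The \emph{rank} of a finitely generated projective module $P$ is $\dim_k(k\otimes_RP)$.

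\begin{theorem}\label{projective}
Finitely generated projective $R$-modules of rank at most $4g-4$ are free.
\end{theorem}

\subsection*{Non-free examples}
This bound is also optimal, except possibly over $\mathbb F_2$.

\begin{theorem}\label{nonfree}
If $k\neq\mathbb F_2$, there is a stably free $R$-module of rank $4g-3$ that is not free. Over $\mathbb F_2\Gamma$ and $\mathbb Z\Gamma$ there is one of rank $6g-5$.
\end{theorem}

\subsection*{Topological application}
A finite connected $2$-complex with fundamental group $\Gamma$ is \emph{standard} if it is homotopy equivalent to a wedge of $\Sigma$ and $2$-spheres. Complexes with few $2$-cells are standard when the genus is very large \cite{av,ad}. Non-standard complexes are known for other torsion-free groups, among them the trefoil group \cite{dunwoody} and the Klein bottle group \cite{hm,mannan}; see also \cite{nicholson}. We know of no earlier example for an orientable surface group.

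\begin{theorem}\label{complexes}
Every finite connected $2$-complex $X$ with $\pi_1X\cong\Gamma$ and $\chi(X)\leq1$ is standard. There is one with $\chi(X)=4g-3$ that is not standard.
\end{theorem}

We do not decide what happens for $1<\chi(X)<4g-3$, and we do not treat non-orientable surfaces.

\subsection*{On the method}
As noted in \cite{ad}, Hog-Angeloni's reduction step works for any free action on an $\mathbb R$-tree. The difficulty is that the generators of a module might shrink forever. We show that this leaves behind a non-zero vector space on each leaf of the foliation dual to $T$, and that each dimension of this space costs $2g-2$ in rank. The count is in the spirit of the Gaboriau--Levitt bound on branch points of $\mathbb R$-trees \cite{gl}. The examples come from matrices that satisfy the surface relation up to an error of rank one. Conditions of this kind are known to describe projective modules over the Weyl algebra and the quantum torus \cite{bw,brt}.

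\subsection*{Plan of the paper}
Section \ref{sec:tree} proves Theorem \ref{division}. Sections \ref{sec:germs} and \ref{sec:count} define the vector spaces just mentioned and bound their dimension. Section \ref{sec:small} uses the bound to prove Theorem \ref{projective}. Theorem \ref{euclid} and its applications are in Section \ref{sec:euclid}. The examples are in Section \ref{sec:examples}, which is independent of Sections \ref{sec:tree}--\ref{sec:euclid}.

\subsection*{Notation and terminology}

\subsubsection*{Leaves}
Build $\Sigma$ by gluing opposite sides of a regular $4g$-gon by translations. There is one cone point, of angle $(4g-2)\pi$. Rotate the polygon so that no horizontal or vertical segment joins the cone point to itself. Then every infinite horizontal or vertical ray is dense in $\Sigma$ \cite{keane,mt}. The universal cover $Y$ is CAT(0). It has a horizontal coordinate $h$, and $h(\gamma p)=h(p)+h(\gamma)$ for a homomorphism $h:\Gamma\to\mathbb R$. A \emph{leaf} is a horizontal leaf of $Y$. It is either a line (a \emph{regular} leaf) or a union of $4g-2$ rays from a cone point, going alternately left and right (a \emph{singular} leaf).

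\subsubsection*{The tree}
With the vertical distance, the leaves form an $\mathbb R$-tree $T$ on which $\Gamma$ acts freely (compare \cite{ms}). The projection $\pi:Y\to T$ is $1$-Lipschitz, is isometric on vertical lines, and sends geodesics monotonically onto arcs. So preimages of subtrees are convex. A \emph{direction} at $z\in T$ is a component of $T-z$. The number $v_z\in\{2,4g-2\}$ of directions at $z$ is also the number of ends of the leaf $z$, and each direction lies between two consecutive ends.

\subsubsection*{Norms}
Let $F$ be a free module with a finite basis $f_i$. Give each $f_i$ a location $o_i\in Y$ and a weight $w_i\in\mathbb R$. The \emph{monomial} $s=\gamma f_i$ is located at $\gamma o_i$, and we also view it in $T$ through $\pi$. Put
\[
|s|_z=d(z,\pi(\gamma o_i))+w_i\qquad(z\in T).
\]
For $x\in F$, let $|x|_z$ be the maximum of $|s|_z$ over the monomials occurring in $x$. We call this a \emph{norm} on $F$. Because $T$ is a tree, each $x\neq0$ has a \emph{radius} and a \emph{center} such that
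\[
|x|_z=\rad(x)+d(z,c(x)).
\]
We set $\rad(0)=-\infty$. The \emph{hull} of $x$ is the finite subtree spanned by its monomials. For $F=R$ with weight zero, the diameter of the hull is $|x|=2\rad(x)$.

\subsubsection*{Orthogonality}
Non-zero $y_1,\dots,y_n\in F$ are \emph{orthogonal} if
\[
\Big|\sum c_{\gamma,i}\,\gamma y_i\Big|_z=\max_{c_{\gamma,i}\neq0}|\gamma y_i|_z
\]
for all $z$ and all finite $k$-linear combinations of their translates. Orthogonal elements are linearly independent over $R$.

\section{Division on a tree}\label{sec:tree}

Fix non-zero $y_1,\dots,y_n\in F$. Let $\mathcal G(z,\ell,\eta)$ be the graph whose vertices are the translates $\gamma y_i$, indexed by the pairs $(\gamma,i)$, with $|\gamma y_i|_z\leq\ell+\eta$. Two vertices are adjacent if they share a monomial $s$ with $|s|_z\geq\ell$. This graph is locally finite. The next lemma is a tree version of the bound on extremal graphs in \cite{ad}.

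\begin{lemma}\label{chains}
There is $\eta>0$ such that, for all $z$ and $\ell$, the graph $\mathcal G(z,\ell,\eta)$ has no embedded path with $2^n$ vertices. In particular its components are finite.
\end{lemma}

\begin{proof}
Suppose a vertex with center $c$ and radius $r$ contains a monomial $s$ with $|s|_z\geq\ell$. Then $\ell-r\leq d(z,c)\leq\ell-r+\eta$, and the arcs from $z$ to $c$ and to $s$ agree for a length
\begin{equation}\label{overlap}
\tfrac12\big(d(z,c)+|s|_z-|s|_c\big)\geq\ell-r.
\end{equation}
A path with $2^n$ vertices contains two translates $\gamma y_i,\gamma'y_i$ with no vertex of larger radius between them. Indeed, if the index of largest radius occurs at most once, then some subpath with $2^{n-1}$ vertices avoids it, and we use induction. Applying \eqref{overlap} along the path between these two translates shows that their centers are at most $2\eta$ apart. But $\gamma^{-1}\gamma'\neq1$ lies in a finite set that depends only on $y_1,\dots,y_n$, and $\Gamma$ acts freely. So this is impossible for small $\eta$.
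\end{proof}

A \emph{reduction} replaces some $y_i$ by an element of smaller radius, by adding a $k$-linear combination of translates $\gamma y_j$ with $j\neq i$ and $|\gamma y_j|_z\leq|y_i|_z$ for all $z$. The following is Hog-Angeloni's step \cite{hog}, with a finiteness statement added.

\begin{lemma}\label{reduction}
If $y_1,\dots,y_n$ are not orthogonal, they admit a reduction. It can be chosen from a finite list of substitutions that does not depend on the norm.
\end{lemma}

\begin{proof}
For some $z$ and $\ell$ there is a non-trivial combination of translates, each of norm $\ell$ at $z$, in which all monomials with $|s|_z=\ell$ cancel. We may assume its terms span a connected subgraph of $\mathcal G(z,\ell,0)$. Choose any term of largest radius $r$. After translating and scaling, this term is $y_i$. Let $c$ be its center, so that $d(z,c)=\ell-r$.

By \eqref{overlap} and connectedness, the arcs from $z$ to the centers of all the terms, and to their monomials with $|s|_z=\ell$, pass through $c$. A term of radius $r'$ therefore has its center at distance $r-r'$ from $c$. So its norm is everywhere at most that of $y_i$, and no other term is a translate of $y_i$. The sum $y_i^*$ has $|y_i^*|_c\leq r$. A monomial with $|s|_c=r$ has cancelled unless it lies in the direction of $z$ from $c$. Hence $\rad(y_i^*)<r$.

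Each term is joined to $y_i$ by a chain of fewer than $2^n$ translates, consecutive ones sharing a monomial. This leaves finitely many possibilities for the set of terms and the set of monomials to be cancelled. For each possibility, fix one choice of non-zero coefficients that does the cancelling, if there is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
By Lemma \ref{reduction} a single non-zero element is orthogonal, so $R$ has no zero divisors and $a\neq0$. Every $x-qy$ therefore satisfies a non-trivial relation with $y$. By Lemma \ref{chains} with $n=1$, no two translates of $y$ are adjacent. So if $\rad(x)\geq\rad(y)$, the proof of Lemma \ref{reduction} reduces $x$, using translates of $y$ that each share with $x$ a monomial satisfying $|s|_{c(x)}=\rad(x)$.

Suppose this produces an infinite sequence $x=x_0,x_1,\dots$, with radii decreasing to $\ell\geq\rad(y)$. Take $\eta$ from Lemma \ref{chains} for the single element $y$. Choose $J$ with $\rad(x_J)<\ell+\eta/2$ and put $z=c(x_J)$. All later centers are within $\eta/2$ of $z$. A translate used to reduce $x_j$, $j\geq J$, has norm less than $\ell+\eta/2$ at $z$ and shares with $x_j$ a monomial with $|s|_z>\ell-\eta/2$. By the choice of $\eta$, this monomial occurs in no other such translate. Considering the first time the translate is used, we see that it shares a monomial with $x_J$. So only finitely many translates are used. Then the $x_j$ involve finitely many monomials and have finitely many radii, a contradiction.
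\end{proof}

\begin{lemma}\label{closest}
Let $E$ be the span of an orthogonal family, $x\in F$ and $z\in T$. If $\ell=\inf_{u\in E}|x-u|_z$ is finite, then it is attained.
\end{lemma}

\begin{proof}
We may assume $|x|_z<\ell+\eta$. By orthogonality, we need only consider $u$ whose terms are vertices of $\mathcal G(z,\ell,\eta)$. Finitely many components of this graph contain a vertex sharing a monomial with $x$. Deleting from $u$ the terms in the other components does not increase $|x-u|_z$. So the infimum is taken over a finite-dimensional space, on which the norm has finitely many values.
\end{proof}

\begin{remark}
Here is why hyperbolic diameters require a condition on the metric. Let $a,b$ be simple loops meeting once, and put $u=b(1+a)$, $x=u-1$ and $y=u^2$, so that $yx=xy$. Grade $R$ by intersection number with $a$. Since $1+a$ has no left inverse, every $x-qy$ has non-zero parts in degrees $0$ and $1$. Pinch $a$, keeping the base point in the thick part on the side for which $a$ and $b^{-1}ab$ avoid the collar. The hyperbolic diameter of $x-qy$ is at least the width of the collar, while that of $y=b^2(1+b^{-1}ab)(1+a)$ stays bounded.
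\end{remark}

\section{Germs}\label{sec:germs}

\subsection{Setup}
In this section and the next two, $M\neq0$ is a direct summand of a normed free module $F$, and $e:F\to M$ is a retraction. Choose $C$ so that the monomials of $e(s)$ are located within $C$ of $s$ in $Y$. For $A\subset Y$, let $M[A]$ be the $k$-span of the $e(s)$ with $s$ located in $A$.

Let $w$ be the infimum of those $r$ for which $M$ is generated by elements of radius at most $r$. Let $M'$ be the submodule generated by the elements of radius less than $w$. Since $M$ is finitely generated,
\[
Q=M/M'\neq0.
\]
We may assume that all weights are less than $w$. To arrange this, embed $F$ diagonally in $F\oplus F$, place the two copies of $f_i$ at a large distance $t$ from $\pi(o_i)$ in different directions, and lower their weights by $t$. This does not change the norm on $M$.

\subsection{Germs and supports}
Let $O_z$ be the set of monomials with $|s|_z<w$. Every other monomial lies in a direction at $z$. For such a direction $D$, let $F_D$ be the span of $O_z$ and the monomials in $D$, and put $M_D=M\cap F_D$. The space of \emph{germs} at $z$ is
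\[
G_z=M\Big/\sum_DM_D.
\]
Write $[x]_z$ for the germ of $x\in M$, and $\supp x=\{z:[x]_z\neq0\}$. Let $x^D$ be the part of $x$ on the monomials that are in $D$ but not in $O_z$. Its class modulo $M+kO_z$ is the \emph{$D$-component} of $x$. The following facts come directly from the definitions.

\begin{itemize}
\item[(G1)] The components of $x$ sum to zero, and they all vanish if and only if $[x]_z=0$.
\item[(G2)] If $[x]_z=0$, the same holds near $z$. So $\supp x$ is a compact subset of the hull of $x$.
\item[(G3)] Elements of $M_D$ are supported in $D$. So if $[x]_z=0$ and $x=\sum x_D$ with $x_D\in M_D$, then $x_D$ has the germs of $x$ on $D$ and zero germs elsewhere. We call this \emph{cutting} $x$ at $z$.
\item[(G4)] If $z\in\supp x$, then $x$ has monomials outside $O_z$ in two directions, so $|x|_{z'}\geq w+d(z,z')$ for all $z'$. In particular $d(z,c(x))\leq\rad(x)-w$.
\end{itemize}

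By (G4) and the definition of $w$, the module $M$ is spanned by elements whose supports have arbitrarily small diameter.

\begin{lemma}\label{sections}
An element of $M$ has empty support if and only if it lies in $M'$. A family of germs that vanishes off a finite tree, and agrees near each point of $T$ with some element of $M$, comes from a single element of $M$.
\end{lemma}

\begin{proof}
Elements of $M'$ have empty support by (G4). Conversely, let $\supp x$ be empty. The pieces $x_D$ obtained by cutting at $z$ are well defined modulo $M\cap kO_z\subset M'$. Their classes in $Q$ sum to that of $x$, and they vanish for directions missing the hull of $x$. A cut at $z$ also gives a cut at nearby points. So along each edge of the hull, the classes of the forward and backward pieces are constant, up to and including the vertex they leave from. Summing all these classes in two ways gives $(\#\text{vertices})\,x=(\#\text{edges})\,x$ in $Q$. Thus $x\in M'$.

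For the second statement, divide the finite tree at interior points of edges into subtrees $X_1,\dots,X_n$ near which the family is given by $x_1,\dots,x_n\in M$. Order them so that each meets the union of the earlier ones in one point. Suppose $x$ gives the family near $X_1\cup\dots\cup X_{i-1}$. Cut $x_i-x$ at the common point and add to $x$ the piece in the direction of $X_i$. In the end $x$ is correct near the whole tree, and the rest of its support can be cut off.
\end{proof}

\section{Counting germs}\label{sec:count}

\subsection{Windows}
Let $V\subset Y$ be a vertical line missing the cone points, and let $V^-,V^+$ be the closed half-planes to its left and right. For $p\in V$ and $z=\pi(p)$, let $E_p^\pm$ be the image of $M[V^\pm]$ in $G_z$. Let $D_\uparrow,D_\downarrow$ be the two directions at $z$ that $V$ enters. The next lemma is the main use of the retraction.

\begin{lemma}\label{window}
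There are an open interval $I\subset V$ and a finite-dimensional subspace $W\subset M$ such that for all $p\in I$, with $z=\pi(p)$:
\begin{enumerate}
\item every monomial of an element of $W$ lies in $O_z$, $D_\uparrow$ or $D_\downarrow$;
\item every non-zero element of $W$ has non-zero components in $D_\uparrow$ and $D_\downarrow$, so $W$ maps isomorphically to a subspace $W_p\subset G_z$;
\item $E_p^-\cap E_p^+\subset W_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any bounded interval $I$. Let $C'$ bound the distance in $T$ from a point $z$ to the monomials of $O_z$. Call a monomial \emph{central} if it is within $2C$ of $V$ in $Y$ and within $C+C'$ of $\pi(I)$ in $T$. Since $V$ embeds isometrically in $T$, the central monomials span a finite-dimensional space $U$. Keeping $U$ fixed, shrink $I$ so that for all $p\in I$ every central monomial lies in $D_\uparrow$ or $D_\downarrow$.

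Suppose $x_-\in M[V^-]$ and $x_+\in M[V^+]$ have the same germ at $z$. One of the half-planes, say $V^+$, meets the leaf $z$ in a single ray and so maps into $D_\uparrow\cup D_\downarrow\cup\{z\}$. A monomial of $x_+$ in any other direction would be central. So the components in the other directions vanish.

Now let $D=D_\uparrow$. Write $x_-^D\equiv x_+^D+o_-+o_+$ modulo $M$, with $o_\pm\in kO_z$ located in $V^\pm$. The elements
\[
u_1=x_-^D-o_-,\qquad u_2=x_+^D+o_+,\qquad u_3=u_1-x_-
\]
are congruent modulo $M$, so $u=(1-e)u_i$ does not depend on $i$. From $u_1$ and $u_2$ we see that each monomial of $u$ is within $2C$ of both half-planes, and hence of $V$. From $u_1$ and $u_3$ we see that it is within $C$ of $O_z$, or else within $C$ of both $D$ and the complement of $D$. So the $D$-component is represented by $u\in U$.

Consider the subspaces
\[
U_\uparrow=U\cap(M+F_{D_\uparrow}),\quad U_\downarrow=U\cap(M+F_{D_\downarrow}),\quad U_0=U\cap(M+kO_z).
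\]
By (G1), $u\in U_\uparrow\cap U_\downarrow$. Membership in any of the three is witnessed by finitely many monomials, so it persists when $p$ moves slightly. All three are therefore constant near a point of $I$ where the sum of their dimensions is largest. At such a point, choose a basis of a complement to $U_0$ in $U_\uparrow\cap U_\downarrow$. For each basis vector choose $u_\uparrow\in F_{D_\uparrow}$ and $u_\downarrow\in F_{D_\downarrow}$ congruent to it modulo $M$. Let $W$ be the span of the differences $u_\uparrow-u_\downarrow$, and shrink $I$ so that these choices remain valid on it. Then (1) and (2) hold by construction, and (3) holds because a germ is determined by its components.
\end{proof}

Put $\nu=\dim W$. We call the translates of $I$ \emph{windows}, and define $W_p$ on all of them by translation. Every end of every leaf crosses infinitely many windows. The vertical line through a crossing bounds a \emph{far} half-plane, which contains the end, and a \emph{near} one. Far half-planes taken far out on different ends are disjoint. Note also that $[e(s)]_z=0$ unless $s$ is within $C$ of the leaf $z$.

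Let $H_z^{\rm fin}$ be the space of functionals on $G_z$ that vanish on all but finitely many of the $e(s)$.

\begin{lemma}\label{finite}
We have $\dim G_z\leq\dim H_z^{\rm fin}+v_z\nu$. Moreover $H_z^{\rm fin}=0$ for all but countably many $z$.
\end{lemma}

\begin{proof}
Choose a crossing $p_j$ far out on each end. Let $E_j\subset G_z$ come from its far half-plane, and let $G'$ be spanned by the germs of the remaining $e(s)$. Only finitely many of these remaining germs are non-zero, so the dual of $G_z/\sum E_j$ lies in $H_z^{\rm fin}$. If $\sum\xi_j\in G'$ with $\xi_j\in E_j$, then each $\xi_j$ also comes from the near half-plane at $p_j$, so $\xi_j\in W_{p_j}$. Hence $\dim G'\leq\dim H_z^{\rm fin}+v_z\nu$. The spaces $G'$ exhaust $G_z$ as the $p_j$ move outward.

Since $M$ is spanned by elements of small support, non-zero functionals on germs at distinct points are linearly independent as functionals on $M$. Those that vanish on all $e(s)$ outside a given finite set form a finite-dimensional space, and there are countably many such sets.
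\end{proof}

Call a regular point $z$ \emph{generic} if $M[h\leq-N]\to G_z$ is onto for every $N$.

\begin{lemma}\label{generic}
Generic points are comeager in every arc of $T$.
\end{lemma}

\begin{proof}
It suffices to treat $\pi(J)$ for a straight, non-horizontal segment $J\subset Y$. Fix $s$ and $N$. The set of $p\in J$ for which $[e(s)]_{\pi(p)}$ comes from $M[h\leq-N]$ is open, by (G2). By Baire's theorem it is enough to show that it is dense.

Lemma \ref{finite} gives a regular $z_0$ with $\dim G_{z_0}<\infty$. The images of $M[h\leq-N']$ in $G_{z_0}$ stabilize as $N'\to\infty$. For any subsegment $J'$, the left end of $z_0$ crosses translates $\gamma J'$ with $h(\gamma)\to-\infty$. Eventually $[\gamma e(s)]_{z_0}$ lies in the stable image, so it comes from $M[h\leq-N']$ for every $N'$. Translating by $\gamma^{-1}$ gives the required point of $J'$.
\end{proof}

\subsection{One-sided functionals}
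Let $H_z\supset H_z^{\rm fin}$ be the space of functionals on $G_z$ that vanish on $M[h\leq-N]$ for some $N$. Let $K$ be the field of series $\sum_{u\in\mathbb R}c_ut^u$ over $k$ with finitely many terms below any bound. It is an $R$-module through $\gamma\mapsto t^{-h(\gamma)}$. A finitely generated projective module over the domain $k[H_1(\Sigma)]$ has constant rank. So $\rank M$ can be computed using $K$, or any character $\Gamma\to k^*$, in place of the trivial character.

\begin{lemma}\label{functionals}
$\displaystyle\sum_{z\in T/\Gamma}\dim_kH_z\leq\dim_K\Hom_R(Q,K)\leq\rank M$.
\end{lemma}

\begin{proof}
The second inequality is clear. For $\mu\in H_z$, put
\[
\Phi_\mu(x)=\sum_\gamma\mu(\gamma x)\,t^{h(\gamma)}.
\]
This lies in $K$, because $h$ is proper on the $C$-neighborhood of the leaf $z$. It defines an element of $\Hom_R(Q,K)$. Take $\mu_j\in H_{z_j}$, where the $z_j$ belong to a set of orbit representatives and the $\mu_j$ at any one point are independent. Suppose $\sum\kappa_j\Phi_{\mu_j}=0$ is a non-trivial relation over $K$. We may assume some $\kappa_j$ has a non-zero constant term.

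Take the constant term of the relation and group the functionals $x\mapsto\mu_j(\gamma x)$ by the point $\gamma^{-1}z_j$. We get
\[
\sum_z\lambda_z(x)=0\qquad(x\in M),
\]
where $\lambda_z$ is a functional on $G_z$ and the sum is finite for each $x$. Since $\Gamma$ acts freely, some $\lambda_z$ is non-zero. The numbers $h(\gamma)$ that occur are bounded above, so for a single $N$ all the $\lambda_z$ vanish on $M[h\leq-N]$.

Let $z_0$ be generic and outside the orbits of the $z_j$, with directions $D$ and $D'$. By (G3), the functional $\sum_{z\in D}\lambda_z=-\sum_{z\in D'}\lambda_z$ vanishes on both $M_D$ and $M_{D'}$. So it is a functional on $G_{z_0}$, and it is zero because $z_0$ is generic. Now fix $x$ for which the finite set $\{z:\lambda_z(x)\neq0\}$ is non-empty. This set has at least two points, and by Lemma \ref{generic} some such $z_0$ separates one of them from the rest. This is a contradiction.
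\end{proof}

\subsection{The rank inequality}
By Lemmas \ref{finite} and \ref{functionals}, every $G_z$ is finite-dimensional. Number the ends of $z$ cyclically. Along the $j$th end, the subspaces of $G_z$ coming from far half-planes decrease and stabilize at some $A_j$. For a crossing $p$ far out on this end, the near half-plane gives all of $G_z$, so $A_j\subset W_p$ by Lemma \ref{window}(3). Conversely $W_p\subset A_j$, since the corresponding translate of $W$ is located within a bounded distance of $p$. Thus
\begin{equation}\label{ends}
A_j=W_p\quad\text{for all crossings $p$ far enough out on the $j$th end.}
\end{equation}
A non-zero element of $A_j$ has non-zero components in exactly the two directions next to the $j$th end. So any $v_z-1$ of the $A_j$ are independent, and
\[
m_z=\dim G_z-(v_z-1)\nu\geq0.
\]
Put $m=\sum_{z\in T/\Gamma}m_z$.

\begin{proposition}\label{rank}
We have $m\geq1$ and
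\[
\rank M\geq\dim_K\Hom_R(Q,K)\geq(2g-2)\nu+m.
\]
\end{proposition}

\begin{proof}
The space $H_z$ is the annihilator of the $A_j$ belonging to the $v_z/2$ left ends. So $\dim H_z=(v_z/2-1)\nu+m_z$. There is one singular orbit, and Lemma \ref{functionals} gives the inequalities.

Take $x\notin M'$ and an extreme point $z$ of the convex hull of $\supp x$. Number the ends so that $\supp x-z$ lies in the direction between ends $v_z$ and $1$. If $m_z=0$, then by \eqref{ends} we have $[x]_z=\sum_{j\geq2}[x_j]_z$, with $x_j$ in the translate of $W$ at a window on the $j$th end. This equation persists near $z$. Let $j$ be least with $x_j\neq0$, and move slightly along its window into the direction between ends $j-1$ and $j$. By Lemma \ref{window}, the germ of $x_j$ stays non-zero, while those of the later $x_i$ vanish. So $\supp x$ meets this direction, a contradiction.
\end{proof}

\section{Modules of small rank}\label{sec:small}

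If $\rank M\leq4g-4$, Proposition \ref{rank} gives $\nu\leq1$. We take the two cases in turn.

\subsection{The case $\nu=0$}

\begin{lemma}\label{zero}
If $\nu=0$, then $Q$ is free, and any orthogonal basis of $M'$ extends to an orthogonal basis of $M$.
\end{lemma}

\begin{proof}
Here $G_z=0$ outside finitely many orbits, and all $A_j$ vanish. So each $x\in M$ has finite support. By cutting, every non-zero germ at $z$ comes from an element with support $\{z\}$. Hence $Q\cong\bigoplus_zG_z$, which is free.

Suppose $M'$ has an orthogonal basis. We claim that an element $x$ with support $\{z\}$ can be changed modulo $M'$ so that $|x|_z=w$. Given $\epsilon>0$, write $x$ as a sum of elements of radius at most $w+\epsilon$, and keep those centered within $2\epsilon$ of $z$. Their sum has norm at most $w+3\epsilon$ at $z$, and by (G4) it has the germs of $x$ on the closed $\epsilon$-ball about $z$. Cut it at the points of its hull at distance $\epsilon$ from $z$ and remove the outer pieces. The new monomials have $|s|_z<w+\epsilon$, and by Lemma \ref{sections} the result is congruent to $x$ modulo $M'$. Together with (G4), this shows $\inf_{u\in M'}|x-u|_z=w$. The claim follows from Lemma \ref{closest}.

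For each orbit representative $z$, lift a basis of $G_z$ to such elements $x_j$. They have radius $w$ and center $z$, and they complete the basis of $M'$ to a basis of $M$. Consider $y=u+\sum c_{\gamma,j}\gamma x_j$ with $u\in M'$. The center of each $\gamma x_j$ that occurs lies in $\supp y$, so $|y|_{z'}\geq|\gamma x_j|_{z'}$ for all $z'$ by (G4). It follows that $|y|_{z'}\geq|u|_{z'}$ as well. So the basis is orthogonal.
\end{proof}

\subsection{The case $\nu=1$}
We compute $Q$ using a local system on the surface.

Call $z$ \emph{special} if it is singular or $m_z>0$. There are finitely many special orbits. If $z$ is not special, then $G_z=W_p$ at every crossing. In each special leaf choose, equivariantly, a compact subtree whose complement consists of $v_z$ rays on which \eqref{ends} holds at every crossing. Call these subtrees \emph{slits}. They project to finitely many disjoint trees in $\Sigma$. Let $Y^\circ$ be their complement in $Y$.

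For $q\in Y^\circ$, let $\mathcal L_q\subset G_{\pi(q)}$ be the line $W_p$, where $p$ is any crossing joined to $q$ by a horizontal segment in $Y^\circ$. Points near $q$ are joined to the same window. So if $[x]_{\pi(q)}$ spans $\mathcal L_q$, then $[x]_{\pi(q')}$ spans $\mathcal L_{q'}$ for $q'$ near $q$. Declaring these sections flat makes $\mathcal L$ an equivariant local system of rank one on $Y^\circ$.

Put $G_z^0=\sum_jA_j$. Let $\sigma$ be a $1$-chain in $Y^\circ$ with coefficients in $\mathcal L$ whose boundary misses the leaf $z$. Counting upward crossings positively, its intersection with the leaf is an element $\sigma\cdot z\in G_z^0$. After a small homotopy, $\sigma$ crosses the leaf in short vertical segments whose coefficients come from translates of $W$. By Lemma \ref{window}(1), the signed sum $x\in M$ of these coefficients satisfies $\sigma\cdot z'=[x]_{z'}$ for all $z'$ near $z$. So Lemma \ref{sections} gives a homomorphism
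\[
\alpha:H_1(Y^\circ;\mathcal L)\to Q.
\]
Let $Q_0$ be its image. Call a slit \emph{essential} if all $v_z$ of its lines $A_j$ are independent. Let $m'$ be the number of orbits of essential slits, and $m''=\sum_{z\in T/\Gamma}\dim G_z/G_z^0$. Then $m=m'+m''$.

\begin{lemma}\label{homology}
\begin{enumerate}
\item $\mathcal L$ extends to the surface $Y^\bullet$ obtained from $Y^\circ$ by filling in the inessential slits, and $Q_0\cong H_1(Y^\bullet;\mathcal L)$.
\item $Q/Q_0$ embeds in $\bigoplus_zG_z/G_z^0\cong R^{m''}$, with codimension over $k$ at most $\dim H_0(Y^\circ;\mathcal L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At an inessential slit there is a relation $\sum\xi_j=0$ with $0\neq\xi_j\in A_j$. It persists near $z$, and between ends $j$ and $j+1$ it reads $\xi_j+\xi_{j+1}=0$. So the $(-1)^j\xi_j$ form a flat section around the slit. The monodromy is therefore trivial, and $\alpha$ kills the loop around the slit. At an essential slit, a cycle given by such a loop with non-zero coefficient has non-zero intersection with the leaf.

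Now let $\sigma$ be a cycle with $\alpha(\sigma)=0$. It lies in a bounded convex open set, which meets finitely many slits. Separate these from each other by finitely many non-special leaves. Since $\sigma$ has zero intersection with each of them, it splits into cycles lying in convex sets that meet at most one slit. So $\sigma$ is homologous to a sum of loops around distinct slits. Each loop contributes to $\alpha(\sigma)$ only at its own leaf, so only inessential slits occur.

(2) By the definition of the $A_j$, each $x$ has $[x]_z\in G_z^0$ for all but finitely many $z$. So there is a map $Q\to\bigoplus G_z/G_z^0$, and it kills $Q_0$. Suppose it kills $x$. Near each $z$, the germs of $x$ are then the intersections with a chain of short vertical segments crossing the ends of $z$. Cover $\supp x$ by finitely many such neighborhoods, and truncate the chains along non-special leaves so that each point of the support is accounted for once. On each of those leaves the loose ends sum to zero in $G_z$, so they can be joined along the leaf. This gives a cycle that maps to $x$.

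Finally, represent a class in $G_z/G_z^0$ by some $x$. Truncate the family of germs of $x$ at finitely many non-special points close to $z$, keeping only the part around $z$. Near each of these points $x$ is given by a vertical segment, so the truncation leaves loose ends that form a $0$-chain. Doing this for a $k$-basis defines a $k$-linear map $\bigoplus G_z/G_z^0\to H_0(Y^\circ;\mathcal L)$. For an element of its kernel, add a $1$-chain cancelling the loose ends. The resulting family of germs is locally given by elements of $M$. By Lemma \ref{sections} it comes from an element of $Q$, which has the prescribed classes.
\end{proof}

\begin{lemma}\label{one}
If $\nu=1$, then $\rank M\geq2g$. If in addition all finitely generated projective modules of smaller rank are free, then $M$ is free.
\end{lemma}

\begin{proof}
\emph{Case 1: some slit has monodromy $\lambda\neq1$.} The product of the monodromies around the slits in $\Sigma$ is $1$, since $\Sigma$ is orientable. So $m'\geq2$, and $\rank M\geq2g$ by Proposition \ref{rank}. The surface $Y^\bullet/\Gamma$ is homotopy equivalent to a wedge of circles, one of which goes around the given slit. Thus $Q_0$ is the kernel of a map $R^{2g+m'-1}\to R$ with one entry equal to the unit $\lambda-1$. So $Q_0$ is free. Also $H_0(Y^\circ;\mathcal L)=0$, so $Q/Q_0\cong R^{m''}$. Hence $Q$ is free and $M\cong M'\oplus Q$, where $M'$ has smaller rank.

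\emph{Case 2: all monodromies around slits are trivial.} Then $\mathcal L$ is constant on $Y^\circ$, so $Q_0\cong R^{m'}$, and $J=Q/Q_0$ has codimension at most one in $R^{m''}$. It is not all of $R^{m''}$, since $Q\cong R^m$ would contradict Proposition \ref{rank}. So $R^{m''}/J$ is a one-dimensional module $k_\lambda$, and $J\cong I_\lambda\oplus R^{m''-1}$ with $I_\lambda=\ker(R\to k_\lambda)$. An automorphism of $R$ carries $I_\lambda$ to the augmentation ideal. The chain complex of $Y$ and Poincar\'e duality therefore give a non-split exact sequence
\begin{equation}\label{resolution}
0\to R\to R^{2g+m''-1}\to J\to0,
\end{equation}
together with $\dim(k_\lambda\otimes_RJ)=2g+m''-1$ and $\Ext^1_R(J,R)\cong k$. Since $M$ maps onto $J$, we get $\rank M\geq2g$.

By Schanuel's lemma, the kernel of $M\to J$ is finitely generated and projective, of smaller rank than $M$. Suppose it is free, say $R^a$. The class of the extension $M$ in $\Ext^1_R(J,R^a)\cong k^a$ is non-zero, because $J$ is not projective. After a change of basis it is the class of \eqref{resolution} in the first coordinate and zero in the others. So $M\cong R^{2g+m''-1}\oplus R^{a-1}$.
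\end{proof}

\begin{proof}[Proof of Theorem \ref{projective}]
Embed the module as a direct summand of a normed free module. If it is non-zero, Proposition \ref{rank} shows that its rank is positive and $\nu\leq1$. Now use induction on the rank, with Lemmas \ref{zero} and \ref{one}.
\end{proof}

\begin{corollary}\label{orthogonal}
A direct summand of rank less than $2g$ in a normed free module has an orthogonal basis.
\end{corollary}

\begin{proof}
By Proposition \ref{rank} and Lemma \ref{one}, $\nu=0$. By Lemma \ref{zero}, $M'$ is a direct summand of smaller rank. It has an orthogonal basis by induction, and this extends to $M$.
\end{proof}

\section{Euclid's algorithm and its applications}\label{sec:euclid}

\subsection{Proof of Theorem \ref{euclid}}
We may assume that the $x_i$ are non-zero and linearly dependent. By induction on $n$, it is enough to produce one zero entry. We do this by following an orthogonal basis through a family of norms.

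Let $M\subset R^n\oplus R^N$ be the direct summand with basis $(f_i,x_i)$. Fix a norm on $R^N$ with zero weights. For $t\geq0$, locate $f_i$ over $c(x_i)$ and give it weight $\rad(x_i)-t$. The radius $\rad_t(y)$ of a non-zero $y\in M$ is then a piecewise linear function of $t$, with slopes in $\{0,-\frac12,-1\}$. At $t=0$ the basis $(f_i,x_i)$ is orthogonal. By Corollary \ref{orthogonal}, there is an orthogonal basis for every $t$.

Call two bases \emph{equivalent} if they differ by elementary operations, permutations, and multiplication of entries by elements of $k^*\Gamma$.

\subsection*{Claim 1: Orthogonal bases for the same norm are equivalent}
Expand an element of radius $r$ and center $c$ in an orthogonal basis. All the terms have radius at most $r$, and those of radius $r$ have center $c$. Translate the members of both bases so that centers in the same orbit coincide, and order them by radius. The transition matrix and its inverse are then block triangular, with diagonal blocks over $k$. This proves the claim.

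\subsection*{Claim 2: If a basis is orthogonal at $t_0$, then for each $t$ near $t_0$ an equivalent basis is orthogonal at $t$}
Suppose this fails for a sequence $t_j$ converging to $t_0$ from one side. By Lemma \ref{reduction}, after passing to a subsequence, a single substitution $y_i\mapsto y_i^*$ is a reduction at every $t_j$. In the limit, the added terms have norm everywhere at most that of $y_i$. So the new basis is still orthogonal at $t_0$, and $\rad_{t_0}(y_i^*)=\rad_{t_0}(y_i)$. Since $\rad_{t_j}(y_i^*)<\rad_{t_j}(y_i)$, the derivative of the $i$th radius at $t_0$, taken toward the $t_j$, has strictly decreased. The new basis is not orthogonal at any $t_j$ either, so we can repeat the argument indefinitely. But each of the $n$ derivatives has only three possible values. This contradiction proves the claim.

\medskip
By the two claims, the equivalence class of an orthogonal basis is locally constant in $t$. So it is always the class of $(f_i,x_i)$. A relation among the $x_i$ gives a non-zero element $(a,0)\in M$, whose radius is negative for large $t$. An orthogonal basis for such a $t$ has a member of negative radius, and the $R^N$-coordinate of this member must vanish. Permutations and multiplications by $k^*\Gamma$ normalize the group of elementary operations, so they can be performed last and then omitted. Thus elementary operations produce a zero entry. \qed

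\subsection{Proof of Corollary \ref{free}}
Part (1) is immediate. For (2), apply Theorem \ref{euclid} to the first column of an invertible matrix. The non-zero entries that remain form a basis of $R$, so there is just one, and it is a unit. Continue by induction on $n$. Part (3) follows from (1) and the next lemma, whose proof is Bass's method \cite{bass}, as in \cite{av,ad}.

\begin{lemma}\label{integral}
Let $M\subset\mathbb Z\Gamma^N$ be finitely generated with $\mathbb Z$-torsion-free quotient. If $\mathbb Q\otimes M$ is free of rank $n<2g$, then $M$ is free.
\end{lemma}

\begin{proof}
There are a free submodule $E\subset M$ with basis $y_1,\dots,y_n$ and an integer $a\geq1$ with $aM\subset E$. Let $p$ be a prime dividing $a$. The module $M/pM$ embeds in $\mathbb F_p\Gamma^N$, and elementary operations lift to $\mathbb Z\Gamma$. So by Theorem \ref{euclid} we may assume that $y_1,\dots,y_r$ are independent in $M/pM$ and the other $y_i$ lie in $pM$. Dividing the latter by $p$ gives a basis of a free module $E'\subset M$ with $E\cap pM=pE'$. Then $(a/p)M\subset E'$, and we conclude by induction on $a$.
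\end{proof}

\subsection{Standard $2$-complexes}
Let $X$ be a finite connected $2$-complex with fundamental group $\Gamma$. Comparing the chain complexes of $\widetilde X$ and $Y$, Schanuel's lemma shows that $\pi_2X$ is stably free of rank $\chi(X)+2g-2$. If $\chi(X)\leq1$, it is free by Theorem \ref{projective} and Lemma \ref{integral}. A $\pi_1$-isomorphism $\Sigma\to X$ and a basis of $\pi_2X$ then give a map $\Sigma\vee S^2\vee\dots\vee S^2\to X$. It induces a homology isomorphism of universal covers, so it is a homotopy equivalence. This is the first half of Theorem \ref{complexes}.

\section{Non-free modules and a non-standard $2$-complex}\label{sec:examples}

\subsection{The modules}
Let $\Sigma_0$ be $\Sigma$ minus a small open disk, and let $Y_0\subset Y$ be its preimage. The group $\pi_1\Sigma_0$ is free on $a_1,b_1,\dots,a_g,b_g$, and its boundary loop is $\tau=\prod[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$. Let $\Lambda$ be $k$ or $\mathbb Z$. Let $L=\Lambda^n$ be a representation of $\pi_1\Sigma_0$ such that
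\begin{itemize}
\item[(i)] $\tau$ acts by an elementary matrix whose off-diagonal entry is a unit;
\item[(ii)] the normal closure of $\tau$ has zero coinvariants on $L$ and on its dual $L^*$.
\end{itemize}
Let $P$ be the cokernel of $H_1(\partial Y_0;L)\to H_1(Y_0;L)$, and define $P^\vee$ in the same way from $L^*$.

\begin{lemma}\label{stablyfree}
The $\Lambda\Gamma$-module $P$ is stably free of rank $(2g-2)n+1$. Every homomorphism $P\to\Lambda\Gamma$ has the form $x\mapsto\sum_\gamma(x\cdot\gamma y)\gamma$ for some $y\in P^\vee$, where the dot is the intersection number.
\end{lemma}

\begin{proof}
By (ii), $H_0(Y_0;L)=H_0(Y_0;L^*)=0$. So $H=H_1(Y_0;L)$ is the kernel of a surjection $\Lambda\Gamma^{2gn}\to\Lambda\Gamma^n$, and it is stably free of rank $(2g-1)n$. By (i), $B=H_1(\partial Y_0;L)$ is free of rank $n-1$. Poincar\'e--Lefschetz duality identifies the $\Lambda\Gamma$-dual of $B\to H$ with
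\[
H_1(Y_0,\partial Y_0;L^*)\to H_0(\partial Y_0;L^*).
\]
This map is onto, so $B\to H$ is split injective. Its kernel is $P^\vee$.
\end{proof}

\begin{proposition}\label{injective}
If $\Lambda=k$, every non-zero homomorphism $P\to R$ is injective.
\end{proposition}

To prove this, shrink the removed disks to an orbit of punctures $\Gamma p$. We are free to move $p$ along any path in $Y$. The motion extends to an equivariant isotopy, which carries along the local systems, the homology classes and their intersection numbers. We will find a position in which two given classes touch at just one puncture.

Fix $0\neq x\in P$. It has a well-defined intersection $x\cdot z$, with values in $L$, with each regular leaf $z$ that misses the punctures. Let $X_p\subset T$ be the closed convex hull of the leaves with $x\cdot z\neq0$. Call $\gamma$ a \emph{tip} if $\gamma\pi(p)$ is an extreme point of $X_p$. The tip \emph{points} in the direction $D$ at $\pi(p)$ for which $\gamma D$ contains the rest of $X_p$.

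\begin{lemma}\label{tips}
For each $p$ there is a finite set $Z\subset\Gamma$, with at least two elements, such that $X_p$ is the convex hull of $Z\pi(p)$ and $x$ is carried by every neighborhood of the convex hull of $Zp$ in $Y$. For $p'$ near $p$, the tree $X_{p'}$ lies in the convex hull of $Z\pi(p')$, and every tip at $p$ is a tip at $p'$.
\end{lemma}

\begin{proof}
Choose a bounded convex open set $\Omega$ that carries a representative of $x$ and contains as few punctures as possible. Call them $Zp$. There are at least two, since $x\neq0$ in $P$. An inclusion of open disks with the same punctures is a homotopy equivalence of the punctured disks. So we may shrink $\Omega$ to an arbitrarily thin neighborhood of the convex hull of $Zp$. For $p'$ near $p$, the set $\Omega$ still carries $x$ and has punctures $Zp'$, and it can be shrunk in the same way. Hence $X_{p'}$ lies in the convex hull of $Z\pi(p')$.

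Let $\gamma\pi(p)$ be an extreme point of the convex hull of $Z\pi(p)$, and let a regular leaf $z$ without punctures separate it from the other points of $Z\pi(p)$. If $x\cdot z=0$, then $x$ splits into cycles on the two sides of $z$ in $\Omega$. The cycle on the side of $\gamma p$ is zero in $P$, which contradicts minimality. So $x\cdot z\neq0$. For $p'$ near $p$, any such leaf separating $\gamma p'$ from the rest of $Zp'$ cuts the punctured disk along an arc parallel to $z\cap\Omega$. It therefore also has non-zero intersection with $x$. These leaves accumulate at $\gamma\pi(p')$, so $\gamma$ is a tip at $p'$. Taking $p'=p$ identifies $X_p$.
\end{proof}

In particular $X_p$ varies continuously in the Hausdorff metric, and it does not change when $p$ slides along a leaf.

\begin{lemma}\label{updown}
The puncture can be moved to a regular leaf so that one tip of $x$ points up and another points down.
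\end{lemma}

\begin{proof}
Let $\gamma\pi(p)$ and $\gamma'\pi(p)$ be the ends of a diameter of $X_p$, with midpoint $c$ and length $2r$. Move $p$ along a geodesic to the leaf $\gamma^{-1}c$, and let $t\in[0,r]$ be the distance travelled in $T$. Suppose that at every moment all tips point in the same direction.

We claim that $X_p$ stays in the ball of radius $r-t$ about $c$, and that $\gamma\pi(p)$ and $\gamma'\pi(p)$ stay in $X_p$ and are the points of the original diameter at distance $r-t$ from $c$. This condition is closed, by continuity. Suppose it holds at some moment with $t<r$. The points of $Z\pi(p)$ on the boundary of the ball are tips, and like $\gamma$ they point toward $\gamma^{-1}c$. So for a short time they all move toward $c$ at the rate at which $t$ grows. By Lemma \ref{tips} the condition persists, which proves the claim. At $t=r$ it gives $\gamma\pi(p)=\gamma'\pi(p)$, which is impossible for a free action.

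So at some moment two tips point in different directions $D$ and $D'$. Slide $p$ along its leaf until it borders $D$, and then push it slightly into $D$, onto a regular leaf. Both tips survive. The first points forward and the second points back.
\end{proof}

\begin{proof}[Proof of Proposition \ref{injective}]
Let $x\in P$ and $y\in P^\vee$ be non-zero. We must find translates of them with non-zero intersection number. Position $p$ as in Lemma \ref{updown}. Lemma \ref{tips} applies equally to $y$, so $y$ has a tip. Say it points down, the other case being symmetric. Translate $x$ and $y$ so that this tip and an upward tip of $x$ are both at $p$.

By Lemma \ref{tips}, $x$ is represented by a cycle lying strictly above the leaf of $p$, except for one short arc passing under $p$ with some coefficient $u\in L$. Its intersection with leaves just above $p$ is $\pm(\tau-1)u$, so $(\tau-1)u\neq0$. Likewise $y$ lies strictly below the leaf, except for one short arc passing over $p$ with a coefficient $u^*\in L^*$ such that $u^*\circ(\tau-1)\neq0$. If the arcs are shallow enough, the two cycles cross exactly twice, once on each side of $p$, and
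\[
x\cdot y=\pm u^*\big((\tau-1)u\big).
\]
This is non-zero because $\tau-1$ has rank one.
\end{proof}

\subsection{Proof of Theorem \ref{nonfree}}
By Proposition \ref{injective}, $P$ is not free when $\Lambda$ is a field, since its rank exceeds one. The same follows for $\Lambda=\mathbb Z$ by tensoring with $\mathbb Q$. It remains to give representations satisfying (i) and (ii).

For $k\neq\mathbb F_2$ and $n=2$, choose $\lambda\neq0,1$ and put
\[
a_1\mapsto\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},\qquad
b_1\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
a_2\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
with the other generators acting trivially. Then $\tau$ is elementary with entry $\lambda-1$, and conjugating it by $a_2$ gives (ii).

For $n=3$, define an action $\varphi$ of $\pi_1\Sigma_0$ on the free group $\langle t_1,t_2,t_3\rangle$ by
\[
\varphi(a_1):t_1\mapsto t_1t_2,\qquad
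\varphi(b_1):t_2\mapsto t_2t_3,\qquad
\varphi(a_2):t_1\mapsto t_2\mapsto t_3\mapsto t_1.
\]
Letters not mentioned are fixed, and the other generators act trivially. Then $\varphi(\tau)$ fixes $t_2$ and $t_3$ and sends $t_1$ to $t_1t_2t_3^{-1}t_2^{-1}$. Let $L=\Lambda^3$ be the abelianized action. It satisfies (i), and conjugating $\tau$ by powers of $a_2$ gives (ii). \qed

\subsection{Realizing the module}
Let $X_0$ be the complex of the presentation
\[
\big\langle a_i,b_i,t_1,t_2,t_3\ \big|\ \tau=1,\ \ st_js^{-1}=\varphi(s)(t_j)\big\rangle,
\]
where $s$ runs over the $2g$ letters $a_i,b_i$ and $j=1,2,3$. The relations give $t_1=\varphi(\tau)(t_1)$. So $t_3=1$, and then $t_1=t_2=1$. Thus $\Sigma\subset X_0$ is a $\pi_1$-isomorphism.

Let $X$ be obtained from $X_0$ by deleting the two cells which say that $b_2$ commutes with $t_2$ and $t_3$. These relations still hold in $\pi_1X$. Indeed, $[a_i,b_i]$ commutes with $t_2$ and $t_3$ for $i\neq2$, and hence so does $[a_2,b_2]$. For $j=2,3$ in turn, $b_2$ commutes with $t_{j-1}$, so $a_2b_2a_2^{-1}$ commutes with $t_j$, and therefore $b_2$ does. So $\pi_1X=\Gamma$ and
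\[
\chi(X)=1-(2g+3)+(6g-1)=4g-3.
\]

Since $Y$ is contractible, $\pi_2X_0=H_2(\widetilde X_0,Y)$. The relative chain complex is $\mathbb Z\Gamma^{6g}\to\mathbb Z\Gamma\otimes L$, where the cell $(s,t_j)$ has boundary $s\otimes t_j-1\otimes\varphi(s)t_j$. This is also the chain complex, with coefficients in $L$, of the Cayley graph of $\Gamma$, onto which $Y_0$ deformation retracts. So $\pi_2X_0=H_1(Y_0;L)$, and $\pi_2X$ is the kernel of the map $H_1(Y_0;L)\to\mathbb Z\Gamma^2$ that records the coefficients of the deleted cells.

The submodule $H_1(\partial Y_0;L)$ has a basis consisting of the loop $\tau$ with coefficient $t_j$, for $j=2,3$. This loop runs over two $b_2$-edges, one with coefficient $t_j$ and one with coefficient $t_{j-1}$. So $H_1(\partial Y_0;L)\to\mathbb Z\Gamma^2$ is triangular with diagonal entries in $\pm\Gamma$, and it is an isomorphism. Hence
\[
H_1(Y_0;L)=H_1(\partial Y_0;L)\oplus\pi_2X,
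\]
and $\pi_2X\cong P$ is not free. A standard complex has free $\pi_2$, so $X$ is not standard. This completes the proof of Theorem \ref{complexes}. \qed

\end{document}
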